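\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\cc}{\mathbf{c}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[SPIN SYMPLECTIC $4$-MANIFOLDS NEAR THE BMY LINE]
{SPIN SYMPLECTIC $4$-MANIFOLDS AT BOUNDED DISTANCE FROM THE
BOGOMOLOV--MIYAOKA--YAU LINE}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every allowed lattice point $(\chi,\cc)$ with
$0\le \cc\le 9\chi-120$ is realized by infinitely many pairwise
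non-diffeomorphic simply connected spin symplectic $4$-manifolds which carry
no complex structure. The regions filled previously were separated from the
line $\cc=9\chi$ by a gap growing like a power of $\chi$. As a corollary, the
simply connected $4$-manifold with intersection form $sE_8\oplus qH$ has
infinitely many smooth structures whenever $s\ge0$ is even and
$q\ge 8s+239$ is odd.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $X$ be a closed oriented smooth $4$-manifold with Euler characteristic
$e(X)$ and signature $\sigma(X)$. Its coordinates in the geography plane are
\[
 \chi(X)=\frac{e(X)+\sigma(X)}{4},\qquad \cc(X)=2e(X)+3\sigma(X),
\]
so that $\sigma=\cc-8\chi$. By Freedman's theorem, a simply connected spin $X$
is determined up to homeomorphism by these two numbers. If $X$ is moreover
symplectic with $b_2^+>1$, then $\chi$ is a positive integer, and the theorems
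of Taubes and Rohlin give
\[
 \cc\ge 0\qquad\text{and}\qquad \cc\equiv 8\chi \pmod{16}.
\]
As in \cite{jp}, a lattice point with $\chi>0$ which satisfies these two
conditions is called \emph{allowed}. We study the following two problems.

\medskip
\noindent\textbf{Existence Problem.} \emph{Determine the allowed lattice points
that come from simply connected spin symplectic $4$-manifolds.}

\medskip
\noindent\textbf{Uniqueness Problem.} \emph{At such a point, decide how many
diffeomorphism types occur.}

\medskip
B.~D.~Park and Z.~Szab\'o \cite{ps} realized all allowed points of negative
signature. J.~Park \cite{jp} realized all but finitely many allowed points with
$\cc\le 8.76\chi$, each by infinitely many non-complex symplectic manifolds.
The expected boundary of the realizable region is the Bogomolov--Miyaoka--Yau
(BMY) line $\cc=9\chi$: R.~Fintushel and R.~Stern have conjectured that no simply
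connected symplectic $4$-manifold lies above it (see \cite[\S6]{fhp}).

Progress towards this line is usually measured by a number introduced by
A.~Akhmedov and B.~D.~Park \cite{ap}. For even $s\ge 0$, let $\Lambda_s$ be the
least positive odd integer such that, for every odd $q\ge\Lambda_s$, the form
$sE_8\oplus qH$ of signature $8s$ is realized by infinitely many symplectic and
infinitely many non-symplectic simply connected irreducible $4$-manifolds,
pairwise non-diffeomorphic. Akhmedov, Park and G.~Urz\'ua \cite{apu} proved that
\[
 \Lambda_s\le 8s+O(s^{6/7}),
\]
which fills a region of the form $\cc\le 9\chi-O(\chi^{6/7})$. Recently
S.~Fushida-Hardy, R.~Harris and B.~D.~Park \cite{fhp} used the surfaces of
X.~Roulleau and Urz\'ua \cite{ru} to obtain $\Lambda_s\le 8s+O(s^{4/5}d(s))$,
where $d(s)$ is a certain gap between consecutive primes. Under Cram\'er's
conjecture their error term is $O(s^{4/5}(\log s)^2)$. These are the best
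asymptotic bounds known to us.

We replace the error term by an explicit constant. The new ingredient is a
sequence of spin complex surfaces $Y_k$ on the line $\cc=9\chi-36$, obtained as
abelian covers of Kummer surfaces. For every $k$, the fundamental group of $Y_k$
is carried by a symplectic surface of genus $13$ and square $-6$. One fiber sum
along this surface therefore kills the fundamental group, at a cost which does
not depend on $k$. Knot surgery then produces infinitely many smooth structures.

\begin{theorem}
\label{main}
Every allowed lattice point $(\chi,\cc)$ with
\[
 0\le \cc\le 9\chi-120
\]
is realized by infinitely many simply connected spin symplectic $4$-manifolds
which are pairwise homeomorphic, pairwise non-diffeomorphic, and admit no
complex structure.
\end{theorem}

\noindent\emph{Remark.} The theorem is new in positive signature; in signature
zero much smaller examples are known \cite{b}. It covers all allowed points of
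J.~Park's region $\cc\le 8.76\chi$ with $\chi\ge 500$. For each $\chi$, it leaves
out at most eight allowed points on or below the BMY line. The problem of finding
an infinite family of simply connected symplectic $4$-manifolds, spin or not, at
constant distance from that line was raised by M.~Niepel \cite{n}. The closest
work we know is that of C.~Rito and Roulleau \cite{rr}, who obtain complex
surfaces with $\cc=9\chi-18$ from singular ball quotients and conjecture that all
of them are simply connected.

\begin{corollary}
\label{cor}
For every even $s\ge 0$ we have $\Lambda_s\le 8s+239$.
\end{corollary}

The symplectic BMY conjecture implies $\Lambda_s\ge 8s-1$
\cite[Proposition~12]{fhp}. If it holds, then Theorem~\ref{main} and
Corollary~\ref{cor} are optimal up to the values of the additive constants.

In Section~\ref{sec-2} we construct one symplectic manifold for each lattice
point. In Section~\ref{sec-3} we vary its smooth structure, exclude complex
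structures, and prove Corollary~\ref{cor}. Symplectic and complex structures are
always understood to induce the given orientation.

\section{Construction of spin $4$-manifolds near the BMY line}
\label{sec-2}

We measure the distance from the BMY line by
\[
 \delta(X):=9\chi(X)-\cc(X)=\chi(X)-\sigma(X).
\]
A complex surface of general type has $\delta\ge 0$, and $\delta=0$ only for
quotients of the ball, which have infinite fundamental group. The idea of
killing the fundamental group of such a surface by a fiber sum goes back to
A.~Stipsicz \cite{st}. We first collect what we need about this operation.

\medskip
\noindent\textbf{Definition.} Let $\Sigma\subset X$ and $\Sigma'\subset X'$ be
closed connected oriented surfaces of the same genus and opposite squares in
closed oriented $4$-manifolds. A \emph{fiber sum} $X\sharp_\Sigma X'$ is obtained
by deleting tubular neighborhoods of the two surfaces and identifying the
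boundaries by an orientation-reversing isomorphism of circle bundles. A
\emph{dual sphere} of a surface is an embedded $2$-sphere which meets it
transversely in exactly one point.

\medskip
If a connected surface in a simply connected $4$-manifold has a dual sphere,
then its complement is simply connected. Indeed, the fundamental group of the
complement is normally generated by a meridian, and the meridian bounds a disk.

\begin{lemma}
\label{lem-sum}
Suppose that $X$ and $X'$ are spin and symplectic, and that $\Sigma$ and
$\Sigma'$ are symplectic of genus $g$.
\begin{enumerate}
\item The gluing can be chosen so that $X\sharp_\Sigma X'$ is spin and
symplectic.
\item We have $\sigma(X\sharp_\Sigma X')=\sigma(X)+\sigma(X')$ and
$\chi(X\sharp_\Sigma X')=\chi(X)+\chi(X')+g-1$.
\item If $X'$ is simply connected, $\Sigma'$ has a dual sphere, and the image of
$\pi_1(\Sigma)$ normally generates $\pi_1(X)$, then $X\sharp_\Sigma X'$ is simply
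connected.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale one form so that the two surfaces have the same area. Then (1) is due to
R.~Gompf \cite[Proposition~1.2 and Theorem~1.4]{g}. Part (2) follows from
Novikov additivity and $e(X\sharp_\Sigma X')=e(X)+e(X')+4(g-1)$. In (3) we have
$\pi_1(X'\setminus\Sigma')=1$. By van Kampen's theorem, the fundamental group of
the sum is then the quotient of $\pi_1(X)$ by the normal closure of the image of
$\pi_1(\Sigma)$.
\end{proof}

We also use the following standard facts \cite{g,gs}. Symplectic surfaces
disjoint from $\Sigma$ and $\Sigma'$ stay symplectic in the sum. Two symplectic
surfaces which meet $\Sigma$ and $\Sigma'$ respectively in one positive
transverse point can be joined to a symplectic surface in the sum; genera and
squares add. Positive transverse intersections of symplectic surfaces can be
smoothed symplectically.

By Lemma~\ref{lem-sum}(2), $\delta(X\sharp_\Sigma X')=\delta(X)+\delta(X')+g-1$.
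So we need spin manifolds of unbounded signature for which both $\delta$ and the
genus of a surface carrying $\pi_1$ stay bounded.

\medskip
\noindent\textbf{Curves on a Kummer surface.} We start from F.~Hirzebruch's
arrangement of four elliptic curves \cite{h}, which also underlies \cite{ru}.
Our branching orders are chosen to satisfy the proportionality conditions for
ball quotients of \cite{bhh}; for related covers and Kummer quotients see
\cite{ho}. No uniformization theorem is used below.

Let $\zeta=e^{\pi i/3}$, $\cO=\Z[\zeta]$ and $\theta=1+\bar\zeta$, so that
$\theta\bar\theta=3$. Fix an integer $k\ge1$, put $n=16k$, and let
\[
 A=A_1\times A_2,\qquad A_1=\C/(2\Z+8k\zeta\Z),\qquad A_2=\C/(2\Z+\zeta\Z),
\]
with coordinates $(z,w)$. The two lattices have index $n$ and $2$ in $\cO$. The
linear forms
\[
 \ell_1=w,\qquad \ell_2=w-z,\qquad \ell_3=w-\zeta z,\qquad \ell_4=\theta w-z
\]
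define homomorphisms $A\to\C/\cO$. Their kernels $\wh D_1,\dots,\wh D_4$ are
smooth curves with elliptic components. Up to sign, the determinants of the six
pairs of forms are $1$, $\zeta$, $\zeta-1$, $1$, $\bar\zeta$, $\zeta$, and these
are units of $\cO$. Hence any two of the $\wh D_i$ meet transversely, exactly in
the image of $\cO^2$ in $A$. This image consists of $2n$ points.

Consider the involution
\[
 \iota(z,w)=(-z,\,1-w).
\]
It preserves each $\wh D_i$, because $\ell_i\circ\iota\equiv-\ell_i$ modulo
$\cO$. It has sixteen fixed points $(z_a,w_b)$, $0\le a,b\le 3$, where $z_0=0$
and
\[
 z_a\in\Z+4k\zeta\Z\subset\cO,\qquad
 w_b\in\tfrac12+\Z+\tfrac{\zeta}{2}\Z .
\]
Thus $w_b$ has order two in $\C/\cO$. So does $\theta w_b$, since
$\bar\theta\theta w_b=3w_b\equiv w_b$. It follows that no fixed point lies on any
$\wh D_i$.

Let $S$ be the minimal resolution of $A/\iota$. It is a projective $K3$ surface
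with sixteen exceptional $(-2)$-curves $N_{ab}$. The image $D_i\subset S$ of
$\wh D_i$ is a smooth curve disjoint from the $N_{ab}$, with $e(D_i)=0$ and
$D_i^2=0$. Any two of the $D_i$ meet transversely in the same $n$ points, which
we call the \emph{quadruple points}.

The coordinates $z$ and $w$ induce elliptic fibrations $p_1,p_2:S\to\CP^1$. Their
singular fibers are, respectively,
\[
 2C_a+\sum_b N_{ab}\qquad\text{and}\qquad \Phi_b:=2C'_b+\sum_a N_{ab},
\]
where $C_a$ and $C_b'$ are the $(-2)$-curves coming from $\{z_a\}\times A_2$ and
$A_1\times\{w_b\}$. No component of any $D_i$ lies in a fiber of $p_1$. Fix a
smooth fiber $f$ of $p_1$ which contains no quadruple point.

\begin{lemma}
\label{lem-div}
There are rational functions $u,v$ on $S$ with
\[
 \dv(u)=D_1+D_2+D_3-D_4-8kf,\qquad \dv(v)=D_1+\Phi_1-\Phi_2-\Phi_3 .
\]
\end{lemma}

\begin{proof}
The curve $\wh D_1$ consists of $\{w=0\}$ and $\{w=1\}$, which $\iota$
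interchanges. So $D_1$ is a fiber of $p_2$, and $v$ exists.

The kernel of a nonzero homomorphism $\ell:A\to\C/\cO$ is Poincar\'e dual to a
multiple of $i\,d\ell\wedge d\bar\ell$, with a factor independent of $\ell$. We
have
\[
 |\ell_1|^2+|\ell_2|^2+|\ell_3|^2
 =3|w|^2+2|z|^2-2\,\mathrm{Re}(\theta w\bar z)=|\ell_4|^2+|z|^2 .
\]
Hence $\wh D_1+\wh D_2+\wh D_3-\wh D_4$ is homologous to the kernel of
$z:A\to\C/\cO$, which consists of $16k$ translates of $A_2$. The preimage of $f$
consists of two such translates. Therefore $D_1+D_2+D_3-D_4-8kf$ pulls back to
zero in the cohomology of the blow-up of $A$ at the fixed points, and so it is
zero in $H^2(S;\R)$. On a $K3$ surface such a divisor is principal.
\end{proof}

\noindent\textbf{The surfaces $Y_k$.} Let $\wt S$ be the blow-up of $S$ at the
quadruple points, and let $\cE$ be the sum of the $n$ exceptional curves. The
proper transforms $\wt D_i$ are pairwise disjoint, and
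\[
 \wt D_i^2=\cE^2=-n,\qquad \wt D_i\cdot\cE=n,\qquad K_{\wt S}=\cE,\qquad
 e(\wt S)=24+n.
\]
On $\wt S$ the divisors of Lemma~\ref{lem-div} become
\begin{equation}
\label{eq-div}
\begin{aligned}
 \dv(u)&=\wt D_1+\wt D_2+\wt D_3-\wt D_4+2\cE-8kf,\\
 \dv(v)&=\wt D_1+\cE+\Phi_1-\Phi_2-\Phi_3 .
\end{aligned}
\end{equation}
Let $\pi:Y'\to\wt S$ be the normalization of $\wt S$ in the field
$\C(S)(u^{1/4},v^{1/2})$; see \cite{pa} for abelian covers in general. The
monodromy of $\pi$ around an irreducible curve $B$ is
\[
 g_B=(\ord_B u,\ \ord_B v)\in G:=\Z/4\oplus\Z/2 .
\]
Write $N$ for the union of the twelve curves $N_{ab}$ with $b\ne0$. By
\eqref{eq-div}, the branch curves and their monodromies are as follows.
\[
\begin{array}{c|cccccc}
 B & \wt D_1&\wt D_2&\wt D_3&\wt D_4&\cE&N\\ \hline
 g_B&(1,1)&(1,0)&(1,0)&(3,0)&(2,1)&(0,1)\\
 \text{order}&4&4&4&4&2&2
\end{array}
\]
These elements generate $G$, so $\pi$ is a Galois cover of degree $8$. The only
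singularities of the branch divisor are the $4n$ transverse crossings of $\cE$
with the $\wt D_i$. For each $i$ we have
$G=\langle g_{\wt D_i}\rangle\oplus\langle g_{\cE}\rangle$. Hence each crossing
has a single preimage, near which $\pi$ has the form $(x,y)\mapsto(x^4,y^2)$.
Thus $Y'$ is a smooth projective surface.

Let $R_0,R_1,\dots,R_4,R_N$ be the reduced preimages of
$\cE,\wt D_1,\dots,\wt D_4,N$. Each component of $N$ is a $(-2)$-curve which
meets no other branch curve. Its reduced preimage therefore consists of four
disjoint rational curves, each of square $-1$ and each mapping isomorphically
onto it. We define $Y_k$ to be the smooth projective surface obtained from $Y'$
by contracting these $48$ curves. They are disjoint from $R_0,\dots,R_4$ and
from $F:=\pi^*f$, and we use the same names for the images of these divisors
in $Y_k$.

\begin{lemma}
\label{lem-Y}
The surface $Y_k$ is spin, and
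\[
 \cc(Y_k)=576k,\qquad \chi(Y_k)=64k+4,\qquad \sigma(Y_k)=64k-32 .
\]
In particular, $\delta(Y_k)=36$ for every $k$.
\end{lemma}

\begin{proof}
The ramification formula gives
$K_{Y'}\sim\pi^*\cE+R_0+3(R_1+\dots+R_4)+R_N$, and $\pi^*\cE=2R_0$. Hence
\[
 K_{Y_k}\sim 3(R_0+R_1+R_2+R_3+R_4).
\]
By \eqref{eq-div}, the function $u^{1/4}$ has divisor
$R_0+R_1+R_2+R_3-R_4-2kF$. It follows that $K_{Y_k}\sim 6(R_4+kF)$, so $Y_k$ is
spin.

On $Y'$ we have $R_0+\dots+R_4=\pi^*(\frac12\cE+\frac14\sum\wt D_i)$. Therefore
\[
 \cc(Y_k)=9\cdot 8\cdot\Bigl(\tfrac12\cE+\tfrac14\sum\wt D_i\Bigr)^2
 =72\Bigl(-\frac n4+n-\frac n4\Bigr)=36n .
\]
To find the Euler characteristic we stratify $\wt S$.
\[
\begin{array}{l|c|c}
 \text{stratum}& e&\text{preimages of a point}\\ \hline
 \text{the crossings}&4n&1\\
 \bigcup\wt D_i\ \text{minus the crossings}&-4n&2\\
 \cE\ \text{minus the crossings}&-2n&4\\
 N&24&4\\
 \text{the complement of the branch divisor}&3n&8
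\end{array}
\]
This gives $e(Y')=12n+96$, and so $e(Y_k)=12n+48$. The stated values follow from
$n=16k$, $\chi=(\cc+e)/12$ and $\sigma=\cc-8\chi$.
\end{proof}

\begin{proposition}
\label{pro-Y}
With respect to a K\"ahler form, $Y_k$ contains a connected symplectic surface
$\Sigma$ of genus $13$ and square $-6$ such that $\pi_1(\Sigma)\to\pi_1(Y_k)$ is
surjective.
\end{proposition}

\begin{proof}
The contracted curves lie over fibers of $p_1$, so $p_1$ induces a holomorphic
map $P:Y_k\to\CP^1$. A general fiber of $p_1$ meets $\wt D_1$ and $\wt D_2$
transversely, and the monodromies around these two curves generate $G$. Hence
the general fiber of $P$ is connected.

Every fiber of $P$ has a component of multiplicity one. Over a smooth fiber of
$p_1$ this holds because its proper transform is not a branch curve. Over the
singular fiber $2C_a+\sum_bN_{ab}$ it holds because $N_{a0}$ is not a branch
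curve.

It follows by a standard argument (cf.\ \cite[Lemma~1.5]{no}) that the
fundamental group of a regular fiber surjects onto $\pi_1(Y_k)$. Indeed, let
$U\subset\CP^1$ be the set of regular values. The group $\pi_1(P^{-1}(U))$
surjects onto $\pi_1(Y_k)$. It is generated by the fundamental group of a fiber
together with arbitrary lifts of standard loops around the critical values. As
lifts we may take meridians of components of multiplicity one, and these are
trivial in $Y_k$.

Let $F_0\subset Y_k$ be the support of the fiber of $P$ corresponding to $z=0$.
Some neighborhood of $F_0$ deformation retracts onto $F_0$, and this
neighborhood contains regular fibers. Hence $\pi_1(F_0)\to\pi_1(Y_k)$ is
surjective. We now describe $F_0$.

The curve $\{0\}\times A_2$ meets $\wh D_1,\wh D_2,\wh D_3$ only at $w=0$ and
$w=1$. It meets $\wh D_4$ at the six points with $\theta w\in\cO$, two of which
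are $w=0$ and $w=1$. All these intersections are transverse, and $\iota$
permutes the six points freely. So $C_0$ contains exactly one quadruple point;
let $\cE_0$ be the exceptional curve over it. The proper transform
$\wt C_0\subset\wt S$ is a rational curve of square $-3$. It meets the branch
divisor transversely in six smooth points of that divisor: two on $\wt D_4$, and
one on each of $\cE_0,N_{01},N_{02},N_{03}$. The components of $F_0$ are
therefore the following.

\begin{itemize}
\item The curve $\pi^{-1}(\wt C_0)$ is smooth, and it is connected because
$(3,0)$ and $(0,1)$ generate $G$. It has square $-24$ and Euler characteristic
$8(2-6)+2\cdot2+4\cdot4=-12$. It meets each of the twelve $(-1)$-curves over
$N_{01},N_{02},N_{03}$ once, transversely. Its image $\Gamma\subset Y_k$ is thus
a smooth curve of genus $7$ and square $-12$.
\item The reduced preimage $\Gamma'$ of $\cE_0$ is a four-fold cover of $\cE_0$,
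totally ramified over four points and unramified elsewhere. It has genus $3$ and
square $-8/4=-2$. It meets $\Gamma$ transversely in the four points over
$\wt C_0\cap\cE_0$.
\item Over $N_{00}$ there are eight disjoint spheres. Each meets $\Gamma$ in one
point and misses $\Gamma'$.
\end{itemize}

The eight spheres contribute nothing to $\pi_1(F_0)$, so
$\pi_1(\Gamma\cup\Gamma')\to\pi_1(Y_k)$ is surjective. Let $\Sigma$ be obtained by
symplectically smoothing the four nodes of $\Gamma\cup\Gamma'$. Its genus is
$7+3+3=13$ and its square is $-12-2+2\cdot4=-6$. The inclusion of $\Sigma$ is
homotopic to the map $\Sigma\to\Gamma\cup\Gamma'$ which collapses the four
vanishing circles, and this map is surjective on fundamental groups.
\end{proof}

\noindent\textbf{The second summand.} We build the manifolds to be glued to $Y_k$
from three familiar pieces.

\medskip
\noindent\emph{Example 1.} This is a symplectic version of the three disjoint
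nuclei in a $K3$ surface found by Gompf and T.~Mrowka \cite{gm}. On $\R^4/\Z^4$
use coordinates $x_1,x_2,x_3,y$, with indices read modulo $3$, and the symplectic
form
\[
 \omega=\sum_{i=1}^3\,(dx_{i+1}\wedge dx_{i+2}+dx_i\wedge dy).
\]
For $i=1,2,3$, the tori
\[
 \wh T_i=\{x_i=\tfrac14,\ y=\tfrac i8\},\qquad
 \wh L_i=\{x_{i+1}=0,\ x_{i+2}=\tfrac12\}
\]
are symplectic and meet positively in one point. The involution $-1$ preserves
$\wh L_i$, with four fixed points on it, and moves $\wh T_i$ off itself. The
three sets $\wh L_i\cup\wh T_i\cup(-\wh T_i)$ are pairwise disjoint.

Near each fixed point choose a constant $\omega$-compatible complex structure. If
the point lies on some $\wh L_i$, choose it so that $\wh L_i$ is complex. Resolve
the sixteen singular points of the quotient using these structures, with K\"ahler
forms which agree with $\omega$ outside small neighborhoods of the exceptional
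curves. The result is a symplectic manifold $V$ diffeomorphic to a $K3$ surface.

The manifold $V$ contains three disjoint configurations $T_i\cup L_i\cup L_i'$.
Here $T_i$ is the image of $\wh T_i$, a symplectic torus of square $0$. The
surface $L_i$ comes from $\wh L_i$; it is a symplectic sphere of square $-2$
meeting $T_i$ once, positively. Finally, $L_i'$ is one of the exceptional spheres
which meet $L_i$; it is a dual sphere of $L_i$ and misses $T_i$. Small
translations in $y$ give disjoint parallel copies of $T_i$ with the same
properties.

\medskip
\noindent\emph{Example 2.} Let $J\subset S^3$ be a fibered knot of genus $g\ge1$
with meridian $m$, and let $M_J$ be the result of $0$-surgery on $J$. Then
$S^1\times M_J$ is a bundle over the torus with fiber of genus $g$. It has a
symplectic form for which the fibers and the section $S^1\times m$ are symplectic
and meet positively (see \cite{fs2}). It is parallelizable, so it is spin with
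$\chi=\sigma=0$. The torus $S^1\times m$ has square $0$, and its fundamental
group normally generates that of $S^1\times M_J$.

\medskip
\noindent\emph{Example 3.} Let $B_h$ be a closed oriented surface of genus
$h\ge2$, and choose a surjection $\pi_1(B_h)\to\Z$. Let $Q_h\to B_h$ be the flat
$\R^2/\Z^2$-bundle on which $1\in\Z$ acts by
$M=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The sum of the
area forms of base and fiber is a symplectic form, and the zero section is
symplectic. The vertical tangent bundle is pulled back from a circle, so it is
trivial. Hence $Q_h$ is spin, $\chi(Q_h)=\sigma(Q_h)=0$, and the zero section has
square $0$. The quotient of $\pi_1(Q_h)=\Z^2\rtimes\pi_1(B_h)$ by the normal
closure of $\pi_1(B_h)$ is $\Z^2/(M-I)\Z^2=0$.

\medskip
The lattice points in the next proposition are those of \cite{ps}. We give a
construction because we need the surfaces $\Sigma'$ and $T$. The use of knot
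surgery to produce a gluing surface of prescribed genus follows \cite{apu,fhp}.

\begin{proposition}
\label{pro-Z}
For all integers $j\ge1$ and $r\ge0$ there is a simply connected spin symplectic
$4$-manifold $Z_{j,r}$ with
\[
 \chi(Z_{j,r})=2j+r,\qquad \sigma(Z_{j,r})=-16j,
\]
which contains
\begin{enumerate}
\item a connected symplectic surface $\Sigma'$ of genus $13$ and square $6$ with
a dual sphere, and
\item a symplectic torus $T$ of square $0$ with a dual sphere, both disjoint
from $\Sigma'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from $V$, which has $\chi=2$ and $\sigma=-16$. We modify it near each of
the three configurations in turn. Every sum below is taken along a surface with a
dual sphere in the simply connected manifold built so far. In the piece being
attached, the gluing surface normally generates the fundamental group. So by
Lemma~\ref{lem-sum} the manifold stays simply connected, spin and symplectic.

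First, sum along $T_1$ with the manifold of Example~2 for a knot of genus $9$.
This does not change $\chi$ or $\sigma$. The sphere $L_1$ and a fiber of genus $9$
join to a symplectic surface of genus $9$ and square $-2$. Add four parallel
copies of $T_1$ and smooth the four intersection points. The result is a surface
$\Sigma'$ of genus $13$ and square $-2+8=6$, with dual sphere $L_1'$.

Second, if $r\ge1$, do the same along $T_2$ with a knot of genus $r$, adding just
one parallel copy of $T_2$. This gives a symplectic surface of genus $r+1$ and
square $0$, with dual sphere $L_2'$. Sum along it with the zero section of
$Q_{r+1}$. This raises $\chi$ by $r$ and does not change $\sigma$.

Third, let $T$ be a parallel copy of $T_3$. If $j=1$, then $L_3$ is a dual sphere
of $T$ and we are done. If $j\ge2$, sum along $T_3$ with a regular fiber of the
simply connected spin elliptic surface $E(2j-2)$. This raises $\chi$ by $2j-2$
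and lowers $\sigma$ by $16(j-1)$. The sphere $L_3$ and a section of $E(2j-2)$
join to a dual sphere of $T$.

The last two steps take place away from $\Sigma'\cup L_1'$, so (1) and (2) hold.
\end{proof}

We can now settle the existence part of Theorem~\ref{main}, in a slightly sharper
form.

\begin{theorem}
\label{main-1}
Let $(\chi,\cc)$ be an allowed lattice point and put $\sigma=\cc-8\chi$. Suppose
that either $\sigma<0$, or $\sigma\ge0$ and $\cc\le 9\chi-d$, where
\[
 d=66,\ 84,\ 102,\ 120\qquad\text{for}\qquad
 \sigma\equiv 16,\ 0,\ 48,\ 32\pmod{64},
\]
respectively. Then $(\chi,\cc)$ is realized by a simply connected spin symplectic
$4$-manifold $X$ with $b_2^+>1$ which contains a symplectic torus $T$ of square
$0$ with a dual sphere.
\end{theorem}

\begin{proof}
If $\sigma=-16j<0$, then $r:=\chi-2j=\cc/8$ is non-negative, and we take
$X=Z_{j,r}$.

Suppose that $\sigma\ge0$. Since $16$ divides $\sigma$, there are unique integers
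$k\ge1$ and $j\in\{1,2,3,4\}$ with $\sigma=64k-32-16j$. In each of the four cases
$d=48+18j$. By hypothesis, $r:=9\chi-\cc-d$ is non-negative. Let
\[
 X=Y_k\,\sharp_{\Sigma}\,Z_{j,r}
\]
be the fiber sum along the surfaces $\Sigma$ and $\Sigma'$ of
Propositions~\ref{pro-Y} and~\ref{pro-Z}. By Lemmas~\ref{lem-sum}
and~\ref{lem-Y}, for a suitable gluing $X$ is simply connected, spin and
symplectic, with
\[
 \sigma(X)=64k-32-16j,\qquad \chi(X)=(64k+4)+(2j+r)+12 .
\]
Thus $\sigma(X)=\sigma$ and $\delta(X)=48+18j+r=9\chi-\cc$. It follows that
$\chi(X)=\chi$ and $\cc(X)=\cc$. The torus $T$ and its dual sphere miss
$\Sigma'$, so they survive in $X$.

In both cases $\chi\ge2$, so $b_2^+(X)=2\chi-1>1$.
\end{proof}

\noindent\emph{Remarks.} 1. Taking $j=1$ and $r=0$ gives simply connected spin
symplectic manifolds on the line $\cc=9\chi-66$, with $\chi=64k+18$ for every
$k\ge1$. The first has intersection form $2E_8\oplus147H$.

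2. We do not claim that the constants are optimal, nor that the complex surfaces
$Y_k$ are simply connected.

\section{Proof of Theorem~\ref{main}}
\label{sec-3}

Fix $X$ and $T$ as in Theorem~\ref{main-1}. Because of the dual sphere, $[T]$ is
a nonzero homology class and $X\setminus T$ is simply connected. We regard the
Seiberg--Witten invariant $SW_X$ as an element of the integral group ring of
$H^2(X;\Z)$, and we use two known results. The first is due to C.~Taubes. The
second is the knot surgery theorem of Fintushel and Stern, in the form which does
not require a cusp neighborhood.

\begin{theorem}[\cite{t1,t2}]
\label{taubes}
Let $(W,\omega)$ be a closed simply connected symplectic $4$-manifold with
$b_2^+>1$ and canonical class $K$. Then the coefficient of $K$ in $SW_W$ is
$\pm1$, and every basic class $\kappa\ne K$ satisfies
$\kappa\cdot[\omega]<K\cdot[\omega]$.
\end{theorem}

\begin{theorem}[\cite{fs2,f}]
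\label{knot}
Let $W$ be a closed simply connected $4$-manifold with $b_2^+>1$, and let
$T\subset W$ be a homologically essential torus of square $0$ with simply
connected complement. For a knot $J$ with symmetrized Alexander polynomial
$\Delta_J$, the knot surgery manifold $W_J=W\sharp_T(S^1\times M_J)$ is
homeomorphic to $W$, and
\[
 SW_{W_J}=SW_W\cdot\Delta_J(t),\qquad t=\exp(2[T]).
\]
If $W$ and $T$ are symplectic and $J$ is fibered, then $W_J$ is symplectic.
\end{theorem}

Let $\mu(W)$ be the largest absolute value of a coefficient of $SW_W$. It is an
invariant of the oriented diffeomorphism type. For $m\ge1$, let $X_m$ be obtained
from $X$ by knot surgery along $T$ with the connected sum of $m$ figure-eight
knots. This knot is fibered, so $X_m$ is a simply connected spin symplectic
manifold homeomorphic to $X$. Theorem~\ref{main} follows from the next two claims.

\medskip
\noindent\textbf{Claim 1.} \emph{We have $\mu(X_m)\to\infty$ as $m\to\infty$. In
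particular, the $X_m$ represent infinitely many diffeomorphism types.}

\begin{proof}[Proof of Claim 1]
Group the terms of $SW_X$ according to the cosets of $2[T]\Z$ in $H^2(X;\Z)$:
\begin{equation}
\label{eq-sw}
 SW_X=\sum_\nu \exp(\kappa_\nu)\,a_\nu(t).
\end{equation}
Here the $\kappa_\nu$ lie in distinct cosets and the $a_\nu$ are nonzero Laurent
polynomials. The sum is not empty, by Theorem~\ref{taubes}. By
Theorem~\ref{knot}, passing to $X_m$ replaces each $a_\nu$ by $a_\nu\Delta^m$,
where $\Delta(t)=-t+3-t^{-1}$.

Fix one index $\nu$. Choose $t_0$ on the unit circle, close to $-1$, with
$a_\nu(t_0)\ne0$ and $|\Delta(t_0)|>1$. The polynomial $a_\nu\Delta^m$ has $O(m)$
terms, while its absolute value at $t_0$ grows exponentially in $m$. So its
largest coefficient in absolute value tends to infinity.
\end{proof}

\noindent\textbf{Claim 2.} \emph{For large $m$, the manifold $X_m$ admits no
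complex structure.}

\begin{proof}[Proof of Claim 2]
Let $W$ be a complex surface with the oriented homeomorphism type of $X$. It is
K\"ahler because $b_1=0$, and minimal because it is spin. Since $b_2^+>1$, the
classification of surfaces shows that $W$ is either of general type or
diffeomorphic to an elliptic surface $E(\chi)_{a,b}$ with coprime multiplicities
$a,b\ge1$. In the first case the nonzero coefficients of $SW_W$ are $\pm1$
\cite{w}. In the second case they are, up to sign, the binomial coefficients
$\binom{\chi-2}{i}$ (\cite{fs1}; see also \cite[Chapter~3]{gs}). In either case
$\mu(W)\le2^{\chi}$. By Claim~1, $X_m$ violates this bound for large $m$.
\end{proof}

This completes the proof of Theorem~\ref{main}. The proof shows that its
conclusion holds at every lattice point covered by Theorem~\ref{main-1}.

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $s\ge0$ be even and let $q\ge8s+239$ be odd. The form $sE_8\oplus qH$ has
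$\sigma=8s$ and $\chi=(8s+q+1)/2$. It determines an allowed lattice point with
\[
 9\chi-\cc=\chi-\sigma=\frac{q+1-8s}{2}\ge120 .
\]
Let $X$ be the manifold given by Theorem~\ref{main-1} for this point. Its
intersection form is even and indefinite, so it is $sE_8\oplus qH$. The $X_m$
provide infinitely many symplectic manifolds with this form.

For the non-symplectic ones, define $X_m'$ in the same way using the knot $5_2$,
whose Alexander polynomial is $\Delta(t)=2t-3+2t^{-1}$. The proof of Claim~1
shows that $\mu(X'_m)\to\infty$. Suppose that $X_m'$ were symplectic. By
Theorem~\ref{taubes}, its canonical class could not lie strictly between two
basic classes on a line. In the notation of \eqref{eq-sw}, it would therefore
correspond to the highest or lowest term of some $a_\nu\Delta^m$. The
coefficients of these terms are even, which contradicts Theorem~\ref{taubes}.

Finally, all the $X_m$ and $X_m'$ are irreducible. They have nonzero
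Seiberg--Witten invariant, so in any connected sum decomposition one summand has
$b_2^+=0$. That summand is simply connected and spin. By Donaldson's theorem it
has $b_2=0$, so it is homeomorphic to $S^4$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ap} A. Akhmedov and B. D. Park, \emph{Geography of simply connected spin
symplectic $4$-manifolds}, Math. Res. Lett. \textbf{17} (2010), 483--492.

\bibitem{apu} A. Akhmedov, B. D. Park and G. Urz\'ua, \emph{Spin symplectic
$4$-manifolds near Bogomolov--Miyaoka--Yau line}, J. G\"okova Geom. Topol.
\textbf{4} (2010), 55--66.

\bibitem{bhh} G. Barthel, F. Hirzebruch and T. H\"ofer,
\emph{Geradenkonfigurationen und Algebraische Fl\"achen}, Vieweg, 1987.

\bibitem{b} R. \.{I}. Baykur, \emph{Small exotic $4$-manifolds with signature
zero}, arXiv:2611.39081.

\bibitem{f} R. Fintushel, \emph{Knot surgery revisited}, in: Floer homology,
gauge theory, and low-dimensional topology, Clay Math. Proc. \textbf{5}, Amer.
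Math. Soc., 2006, 195--224.

\bibitem{fs1} R. Fintushel and R. Stern, \emph{Rational blowdowns of smooth
$4$-manifolds}, J. Differential Geom. \textbf{46} (1997), 181--235.

\bibitem{fs2} R. Fintushel and R. Stern, \emph{Knots, links, and $4$-manifolds},
Invent. Math. \textbf{134} (1998), 363--400.

\bibitem{fhp} S. Fushida-Hardy, R. Harris and B. D. Park, \emph{Slope
inequalities for the geography problem of spin symplectic $4$-manifolds},
arXiv:2608.25889.

\bibitem{g} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of
Math. \textbf{142} (1995), 527--595.

\bibitem{gm} R. Gompf and T. Mrowka, \emph{Irreducible $4$-manifolds need not be
complex}, Ann. of Math. \textbf{138} (1993), 61--111.

\bibitem{gs} R. Gompf and A. Stipsicz, \emph{$4$-manifolds and Kirby calculus},
Grad. Stud. Math. \textbf{20}, Amer. Math. Soc., 1999.

\bibitem{h} F. Hirzebruch, \emph{Chern numbers of algebraic surfaces: an
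example}, Math. Ann. \textbf{266} (1984), 351--356.

\bibitem{ho} R.-P. Holzapfel, \emph{Complex hyperbolic surfaces of abelian type},
Serdica Math. J. \textbf{30} (2004), 207--238.

\bibitem{n} M. Niepel, \emph{Examples of symplectic $4$-manifolds with positive
signature}, arXiv:math/0601690.

\bibitem{no} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci.
\'Ecole Norm. Sup. \textbf{16} (1983), 305--344.

\bibitem{pa} R. Pardini, \emph{Abelian covers of algebraic varieties}, J. Reine
Angew. Math. \textbf{417} (1991), 191--213.

\bibitem{ps} B. D. Park and Z. Szab\'o, \emph{The geography problem for
irreducible spin four-manifolds}, Trans. Amer. Math. Soc. \textbf{352} (2000),
3639--3650.

\bibitem{jp} J. Park, \emph{The geography of spin symplectic $4$-manifolds},
Math. Z. \textbf{240} (2002), 405--421; arXiv:math/0008161.

\bibitem{rr} C. Rito and X. Roulleau, \emph{On a sequence of singular ball
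quotient surfaces on the line $K^2=9\chi-18$}, arXiv:2510.09588.

\bibitem{ru} X. Roulleau and G. Urz\'ua, \emph{Chern slopes of simply connected
complex surfaces of general type are dense in $[2,3]$}, Ann. of Math.
\textbf{182} (2015), 287--306.

\bibitem{st} A. Stipsicz, \emph{Simply connected $4$-manifolds near the
Bogomolov--Miyaoka--Yau line}, Math. Res. Lett. \textbf{5} (1998), 723--730.

\bibitem{t1} C. Taubes, \emph{The Seiberg--Witten invariants and symplectic
forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem{t2} C. Taubes, \emph{More constraints on symplectic forms from
Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995), 9--13.

\bibitem{w} E. Witten, \emph{Monopoles and four-manifolds}, Math. Res. Lett.
\textbf{1} (1994), 769--796.

\end{thebibliography}

\end{document}
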